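\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\DD}{\mathbb D}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\left\langle #1\right\rangle}

\begin{document}

\title[Chern slopes and K\"ahler--Einstein metrics]
{Chern Slopes and K\"ahler--Einstein Metrics on Fibered Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

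\begin{abstract}
Let \(X\) be the total space of a Kodaira fibration. We prove that
\[
  c_1^2(X)\leq\frac{53}{18}\,c_2(X).
\]
This answers LeBrun's question whether the Chern slopes of Kodaira
fibrations are bounded away from \(3\). We also show that any fibration on
a minimal surface of general type with slope near \(3\) has a definite
fraction of its Euler characteristic in the singular fibers, and we improve
Vojta's canonical class inequality by the factor \(17/18\) in every genus.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:introduction}

Let \(X\) be a smooth complex projective surface. A \emph{fibration} is a
surjective holomorphic map \(f:X\to C\), with connected fibers, onto a
smooth curve. Write \(b\) for the genus of \(C\) and \(g\) for the genus of
a general fiber, and set
\[
  K_f:=K_X-f^*K_C,
  \qquad
  e_f:=c_2(X)-(2g-2)(2b-2).
\]
The integer \(e_f\) is nonnegative. It is the contribution of the singular
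fibers to the Euler characteristic, and when the critical points of \(f\)
are isolated it is the sum of their Milnor numbers. A \emph{Kodaira
fibration} is a fibration without critical points whose fibers are not all
isomorphic. In that case \(X\) is minimal of general type, \(b\geq2\),
\(g\geq3\), and \(e_f=0\). The \emph{slope} \(c_1^2(X)/c_2(X)\) is then
greater than \(2\), and it is at most \(3\) by the Bogomolov--Miyaoka--Yau
inequality. The following question is due to LeBrun (see \cite{LeB00} and
the discussions in \cite{CR09,Cat17}).

\begin{problem}
\label{prob:lebrun}
Is there a constant \(r<3\) such that every Kodaira fibration satisfies
\(c_1^2(X)\leq r\,c_2(X)\)?
\end{problem}

Liu proved that the slope of a Kodaira fibration never equals \(3\)
(see \cite{Liu96}, and also \cite{Kot99}). Koziarz and Mok extended this to
submersions between ball quotients of higher dimension (see \cite{KM10}).
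These results exclude equality but give no uniform gap, and we know of no
earlier upper bound below \(3\). The largest slope known to us is \(8/3\),
attained by examples of Catanese and Rollenske (see \cite{CR09}). Our first
theorem solves Problem~\ref{prob:lebrun} in a form that allows singular
fibers.

\begin{theorem}
\label{thm:main}
There is a universal constant \(\eps_0>0\) such that every fibration
\(f:X\to C\) on a minimal surface of general type satisfies
\begin{equation}
\label{eq:main}
  3c_2(X)-c_1^2(X)+e_f\geq\eps_0\,c_1^2(X).
\end{equation}
In particular, every Kodaira fibration has slope at most \(3/(1+\eps_0)\).
\end{theorem}

The term \(e_f\) cannot be dropped, because some compact ball quotients
fiber over curves. For these, \eqref{eq:main} reads
\(e_f\geq3\eps_0c_2(X)\), a uniform version of the theorem of Liu and
Koziarz--Mok in dimension two.

The constant \(\eps_0\) comes from a compactness argument. Our second
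theorem gives an explicit constant. Recall that \(f\) is \emph{semistable}
if its fibers are reduced nodal curves containing no \((-1)\)-curve.

\begin{theorem}
\label{thm:explicit}
Let \(f:X\to C\) be a non-isotrivial semistable fibration with \(g\geq2\)
and with \(s\geq0\) singular fibers. Then
\begin{equation}
\label{eq:canonical-class}
  K_f^2\leq\frac{17}{18}\,(2g-2)(2b-2+s).
\end{equation}
In particular, every Kodaira fibration satisfies
\begin{equation}
\label{eq:slope}
  c_1^2(X)\leq\frac{53}{18}\,c_2(X),
  \qquad
  \operatorname{sign}(X)\leq\frac{17}{54}\,\chi(X).
\end{equation}
\end{theorem}

With \(1\) in place of \(17/18\), inequality \eqref{eq:canonical-class} is
Vojta's canonical class inequality (see \cite{Voj88}), which Tan and Liu
showed to be strict (see \cite{Tan95,Liu96}). We do not claim that
\(17/18\) is optimal. An example in Section~\ref{sec:questions} shows that
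it cannot be lowered below \(5/6\).

\subsection*{Outline of the proof}

We follow the strategy by which Min, Zheng and Zhu bound the simplicial
volume of K\"ahler surfaces (see \cite{MZZ26}). They turn a nef canonical
class into metrics that have a fixed Ricci lower bound and whose volumes are
intersection numbers. They then apply a Riemannian comparison theorem whose
constant depends only on the dimension. Their metrics are twisted
K\"ahler--Einstein metrics, and their comparison theorem is Gromov's. We
need the Einstein equation itself, so we use the untwisted metric on the
canonical model, and we apply volume comparison and \(\eps\)-regularity.

Let \(u\) be the energy density of \(f\) for this metric and the hyperbolic
metric of \(C\), and let \(W\) be the trace-free curvature tensor. The
averages of \(u\) and of \(|W|^2\) are ratios of characteristic numbers. If
the left side of \eqref{eq:main} is small compared with \(c_1^2(X)\), then
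Proposition~\ref{prop:pinching} shows that
\[
  |W|^2+\Bigl(u-\frac23\Bigr)^2
\]
has small average. The Ricci bound converts this into a pointwise statement
on a ball of definite radius, however large or collapsed the surface is. In
the limit we obtain a holomorphic function of constant energy density
\(2/3\) on a piece of the complex hyperbolic plane.
Lemma~\ref{lem:local} shows that there is none. That a submersion from an
exact ball quotient forces equality in a Schwarz lemma is the observation
behind \cite{KM10}.

For Theorem~\ref{thm:explicit} we use the K\"ahler--Einstein metrics of the
fibers. As in \cite{Liu96}, the number \(K_f^2\) is a Weil--Petersson area.
Royden's theorem reduces \eqref{eq:canonical-class} to the estimate
\[
  \lVert q\rVert_{L^1}^2\leq\frac{17}{18}\area(S)\,\lVert q\rVert_{L^2}^2
\]
for holomorphic quadratic differentials \(q\) on a closed hyperbolic surface
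\(S\). That some constant below \(1\) works here follows from Hedenmalm's
theorem on zero packing and McMullen's formula for the Weil--Petersson
metric (see \cite{Hed20,McM08,AIPP15}). This would already give a very
small gap in Problem~\ref{prob:lebrun}, although we have not seen that
consequence recorded. We obtain \(17/18\) by a different argument, which
compares the distribution of \(\bigl|\nabla\log|q|\bigr|\) with that of a
rotationally symmetric model. The model is the hyperbolic version of the
circular cell used to approximate Abrikosov vortex lattices. The analogy
with such lattices appears in \cite{Hed20}.

\section{Canonical metrics and the energy of a fibration}
\label{sec:energy}

In this section \(X\) is a minimal surface of general type and
\(f:X\to C\) is a fibration with \(b\geq2\). Abbreviate
\(c_1^2=c_1^2(X)\) and \(c_2=c_2(X)\), and set
\begin{equation}
\label{eq:defect}
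  \eps(f):=\frac{3c_2-c_1^2+e_f}{c_1^2}.
\end{equation}

\subsection{Nef canonical bundles and Chern numbers}

For a K\"ahler form \(\omega=i g_{j\bar k}\,dz^j\wedge d\bar z^k\), the
Ricci form is \(-i\partial\bar\partial\log\det(g_{j\bar k})\). Tensors are
written in unitary frames, repeated indices are summed, and the squared norm
of a tensor is the sum of the squared moduli of its components. The sign of
the curvature is fixed by \(\Ric_{i\bar j}=R_{i\bar jk\bar k}\).

The bundle \(K_X\) is nef and big. Contracting the \((-2)\)-curves of \(X\)
gives the canonical model \(Y\). Its singular points \(p\) are modeled on
\(\mathbb C^2/G_p\), with \(G_p\subset\mathrm{SU}(2)\) finite. By the
Aubin--Yau theorem and its orbifold version, \(Y\) has an orbifold K\"ahler
form \(\omega\) whose Ricci form is \(-\omega\)
(see \cite{Aub78,Yau78,Kob85}). Its volume is
\begin{equation}
\label{eq:volume}
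  \vol(Y)=\frac12\int_Y\omega^2=2\pi^2c_1^2.
\end{equation}
We write \(\av{\,\cdot\,}\) for the average over \(Y\). The trace-free part
of the curvature is
\begin{equation}
\label{eq:W}
  W_{i\bar jk\bar l}
  :=R_{i\bar jk\bar l}
   +\frac13\bigl(\delta_{ij}\delta_{kl}+\delta_{il}\delta_{kj}\bigr).
\end{equation}

Since \(b\geq2\), the map \(f\) is constant on rational curves, so it
descends to \(Y\). Let \(\omega_C\) be the area form of the metric of
curvature \(-1\) on \(C\). Put
\[
  \eta:=f^*\omega_C,
  \qquad
  u:=\operatorname{tr}_\omega\eta.
\]
Both are smooth in the orbifold charts.

\begin{lemma}
\label{lem:chern}
Let \(N\) be the number of singular points of \(Y\). Then
\begin{equation}
\label{eq:chern}
  \av u=\frac{2(c_2-e_f)}{c_1^2},
  \qquad
  \frac34\,c_1^2\av{|W|^2}+\frac92\,N\leq3c_2-c_1^2.
\end{equation}
\end{lemma}

\begin{proof}
A general fiber avoids the singular points and has \(\omega\)-area
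\(2\pi(2g-2)\). Integration along the fibers gives
\[
  \int_Yu\,d\vol=\int_Y\eta\wedge\omega
  =4\pi^2(2g-2)(2b-2)=4\pi^2(c_2-e_f).
\]
Division by \eqref{eq:volume} gives the first formula.

The Chern forms of a K\"ahler surface with
\(\Ric_{i\bar j}=-\delta_{ij}\) satisfy
\[
  c_1(\omega)^2=\frac{2}{4\pi^2}\,d\vol,
  \qquad
  c_2(\omega)=\frac1{4\pi^2}\Bigl(\frac23+\frac12|W|^2\Bigr)d\vol.
\]
The integral of \(c_2(\omega)\) is the orbifold Euler number
\[
  e_{\mathrm{orb}}(Y)
  =c_2-\sum_p\Bigl(n_p+1-\frac1{|G_p|}\Bigr)
  \leq c_2-\frac32N,
\]
where \(n_p\geq1\) is the number of curves contracted to \(p\). Hence
\[
  \frac34\,c_1^2\av{|W|^2}
  =3e_{\mathrm{orb}}(Y)-c_1^2
  \leq3c_2-c_1^2-\frac92N.\qedhere
\]
\end{proof}

\subsection{An integral Schwarz lemma}

Let \(f_i\) be the components of \(\partial f\), and let \(f_{ij}=f_{ji}\)
be those of its covariant derivative. Thus
\(\eta_{i\bar j}=f_i\overline{f_j}\) and \(u=\sum_i|f_i|^2\). Since \(f\)
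is holomorphic and \(C\) has curvature \(-1\), the Ricci identity gives
\begin{equation}
\label{eq:ricci-identity}
  \nabla_{\bar k}f_{ij}
  =R_{j\bar ki\bar m}f_m+f_if_j\overline{f_k}.
\end{equation}
Its trace yields the Chern--Lu formula
\begin{equation}
\label{eq:chern-lu}
  \nabla_{\bar k}\nabla_ku=\sum_{i,j}|f_{ij}|^2-u+u^2.
\end{equation}

\begin{lemma}
\label{lem:schwarz}
We have \(0\leq u\leq1\) and
\begin{equation}
\label{eq:integral-schwarz}
  \av{u^2\Bigl(u-\frac23\Bigr)}+2\av{|\partial u|^2}\leq\av{|W|}.
\end{equation}
\end{lemma}

\begin{proof}
At a maximum point of \(u\), formula \eqref{eq:chern-lu} gives
\(u^2\leq u\). Hence \(u\leq1\).

Since \(\nabla_k\eta_{i\bar j}=f_{ik}\overline{f_j}\), the \((1,0)\)-part
\(\nabla'\eta\) of the covariant derivative has squared norm
\(u\sum|f_{ij}|^2\). Multiplying \eqref{eq:chern-lu} by \(u\) and
integrating therefore gives
\begin{equation}
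\label{eq:first-bochner}
  -\av{|\partial u|^2}=\av{|\nabla'\eta|^2}-\av{u^2}+\av{u^3}.
\end{equation}

We compute \(\av{|\nabla'\eta|^2}\) in a second way. As \(\eta\) is closed,
\[
  \nabla_k\eta_{i\bar j}=\nabla_i\eta_{k\bar j},
  \qquad
  \nabla_{\bar k}\eta_{k\bar j}=\nabla_{\bar j}u.
\]
Write \(R(\eta,\eta):=R_{i\bar jk\bar l}\eta_{j\bar i}\eta_{l\bar k}\), and
define \(W(\eta,\eta)\) in the same way. The form \(\eta\) has rank at most
one, so \(|\eta|=u\). The Einstein equation gives
\[
  [\nabla_i,\nabla_{\bar k}]\eta_{k\bar j}
  =\eta_{i\bar j}+R_{i\bar km\bar j}\eta_{k\bar m}.
\]
Integrating by parts twice, we obtain
\begin{align*}
  \av{|\nabla'\eta|^2}
  &=-\av{\eta_{j\bar i}\nabla_{\bar k}\nabla_i\eta_{k\bar j}}\\
  &=-\av{\eta_{j\bar i}\nabla_i\nabla_{\bar j}u}
    +\av{\eta_{j\bar i}[\nabla_i,\nabla_{\bar k}]\eta_{k\bar j}}\\
  &=\av{|\partial u|^2}+\av{u^2}+\av{R(\eta,\eta)}.
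\end{align*}
By \eqref{eq:W}, \(R(\eta,\eta)=W(\eta,\eta)-\frac23u^2\). Substitution
into \eqref{eq:first-bochner} gives
\[
  \av{u^3}-\frac23\av{u^2}+2\av{|\partial u|^2}=-\av{W(\eta,\eta)}.
\]
Finally, \(|W(\eta,\eta)|\leq|W|u^2\leq|W|\).
\end{proof}

\begin{proposition}
\label{prop:pinching}
Set \(G:=|W|^2+(u-\frac23)^2\). If \(\eps:=\eps(f)\leq1\), then
\begin{equation}
\label{eq:pinching}
  \av G\leq5\sqrt\eps,
  \qquad
  N\leq\eps\vol(Y).
\end{equation}
\end{proposition}

\begin{proof}
Both \(3c_2-c_1^2\) and \(e_f\) are nonnegative, so each is at most
\(\eps c_1^2\). Lemma~\ref{lem:chern} and \eqref{eq:volume} give the bound
on \(N\), and also
\[
  \av{|W|^2}\leq\frac43\eps,
  \qquad
  \frac23-\av u\leq\frac{2e_f}{c_1^2}\leq2\eps.
\]
Insert the identity
\[
  u^2\Bigl(u-\frac23\Bigr)
  =\Bigl(u-\frac23\Bigr)^2\Bigl(u+\frac23\Bigr)
   +\frac49\Bigl(u-\frac23\Bigr)
\]
into \eqref{eq:integral-schwarz}. Since \(u\geq0\), we get
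\[
  \frac23\av{\Bigl(u-\frac23\Bigr)^2}
  \leq\av{|W|}+\frac49\Bigl(\frac23-\av u\Bigr)
  \leq\sqrt{\frac{4\eps}3}+\frac89\eps.
\]
Therefore \(\av G\leq\sqrt{3\eps}+\frac83\eps\leq5\sqrt\eps\).
\end{proof}

\section{Fibered surfaces and ball quotients}
\label{sec:gap}

\subsection{A local obstruction}

Let \(\DD\) be the unit disk with its metric of curvature \(-1\). The
function \(G\) cannot vanish on an open set.

\begin{lemma}
\label{lem:local}
Let \((U,\omega)\) be a K\"ahler surface, not necessarily complete, with
Ricci form \(-\omega\) and with \(W=0\). No holomorphic map
\(f:U\to\DD\) has energy density \(u\equiv2/3\).
\end{lemma}

\begin{proof}
Suppose that \(f\) is such a map. Then \(L:=\ker\partial f\) is a
holomorphic line subbundle of \(T^{1,0}U\). Put \(M:=f^*T^{1,0}\DD\). Let
\(\Theta_L\) and \(\Theta_M\) be the real curvature forms of the induced
Hermitian metrics, normalized so that \(\Theta_M=-\eta\). The map
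\(\partial f\) identifies \(T^{1,0}U/L\) with \(M\) and multiplies lengths
by a constant. Taking determinants gives
\begin{equation}
\label{eq:determinant}
  \Theta_L+\Theta_M=-\omega.
\end{equation}

Let \(\sigma\) be the section of \(L^{-2}\otimes M\) obtained by restricting
\((f_{ij})\) to \(L\otimes L\). Since \(W=0\), formula
\eqref{eq:ricci-identity} becomes
\[
  \nabla_{\bar k}f_{ij}
  =-\frac13\bigl(\delta_{jk}f_i+\delta_{ik}f_j\bigr)+f_if_j\overline{f_k}.
\]
Every term on the right vanishes on \(L\otimes L\), so \(\sigma\) is
holomorphic.

Differentiating \(u\equiv2/3\) gives \(f_{ij}\overline{f_i}=0\). Thus the
symmetric form \((f_{ij})\) annihilates \(L^\perp\). By
\eqref{eq:chern-lu},
\[
  |\sigma|^2=\sum_{i,j}|f_{ij}|^2=u-u^2=\frac29.
\]
A Hermitian line bundle with a holomorphic section of constant nonzero norm
is flat. Hence \(2\Theta_L=\Theta_M\), and \eqref{eq:determinant} gives
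\(\omega=\frac32\eta\). This is impossible because \(\eta\) has rank one.
\end{proof}

\subsection{Ricci lower bounds and the uniform gap}

We use two results from Riemannian geometry. Neither requires a lower bound
on volume or on injectivity radius.

The first is the Bishop--Gromov theorem, which holds on complete orbifolds
(see \cite{Bor93}). In real dimension four, if \(\Ric\geq-1\), there is a
universal \(A\) such that
\begin{equation}
\label{eq:bishop}
  \vol B_2(x)\leq A,
  \qquad
  \vol B_r(x)\geq A^{-1}r^4\vol B_2(x)
  \quad\text{for }0<r\leq2.
\end{equation}

The second is the \(\eps\)-regularity theorem for Einstein four-manifolds
(see \cite[Section~4]{And92}, and also \cite{CT06}). There are universal
constants \(\tau_0,A'>0\) with the following property. If \(|\Ric|\leq3\),
\(r\leq1\), and \(B_{2r}(x)\) has compact closure, then
\begin{equation}
\label{eq:regularity}
  \frac{r^4}{\vol B_r(x)}\int_{B_r(x)}|\Rm|^2\,d\vol\leq\tau_0
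  \quad\Longrightarrow\quad
  \sup_{B_{r/2}(x)}|\Rm|\leq A'r^{-2}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since \(X\) is of general type, \(g\geq2\). If \(b\leq1\), then
\(e_f\geq c_2\geq c_1^2/3\), and \eqref{eq:main} holds whenever
\(\eps_0\leq1/3\). If the theorem is false, there are therefore fibrations
\(f_n:X_n\to C_n\), with bases of genus at least two, such that
\(\eps(f_n)\to0\). Let \(Y_n\) and \(G_n\) be as in
Section~\ref{sec:energy}.

\smallskip
\noindent\emph{Step 1: Choice of a ball.}
Set
\[
  \overline G_n(x):=\frac1{\vol B_1(x)}\int_{B_1(x)}G_n\,d\vol.
\]
If \(d(x,y)<1\), then \(\vol B_1(y)\leq\vol B_2(x)\leq A\vol B_1(x)\).
Fubini's theorem and Proposition~\ref{prop:pinching} give
\[
  \av{\overline G_n}\leq A\av{G_n}\longrightarrow0.
\]
By \eqref{eq:pinching} and \eqref{eq:bishop}, the points at distance less
than \(2\) from a singular point form a set of volume at most
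\(A\eps(f_n)\vol(Y_n)\). For large \(n\) this is less than half the total
volume. Hence there are points \(x_n\) such that \(B_2(x_n)\) contains no
singular point and
\begin{equation}
\label{eq:good-point}
  \overline G_n(x_n)\longrightarrow0.
\end{equation}

\smallskip
\noindent\emph{Step 2: A smooth limit.}
By \eqref{eq:W}, \(|\Rm|^2\leq A''(1+G_n)\) with \(A''\) universal. Fix
\(r_0\leq1/4\) with \(2A''r_0^4\leq\tau_0\). By \eqref{eq:bishop} and
\eqref{eq:good-point}, the average of \(G_n\) over \(B_{r_0}(x_n)\) tends
to zero. Thus \eqref{eq:regularity} applies for large \(n\), and the
curvature is uniformly bounded on \(B_{r_0/2}(x_n)\).

It follows that \(\exp_{x_n}\) is a local diffeomorphism on a ball in
\(T_{x_n}Y_n\) whose radius is independent of \(n\). Pull back the metric,
the complex structure and the map \(f_n\) to this ball. The pulled-back
metrics are Einstein, have bounded curvature, and have injectivity radius
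bounded below at the origin. In harmonic coordinates, a subsequence
therefore converges smoothly on a smaller ball. The complex structures are
parallel, so we may assume that they converge as well.

Lift the pulled-back maps to the universal cover \(\DD\) of \(C_n\), sending
the origin to \(0\). The lifts are holomorphic, and they are uniformly
Lipschitz by Lemma~\ref{lem:schwarz}. By elliptic estimates, a further
subsequence converges smoothly near the origin. The limit is a holomorphic
map to \(\DD\) from a K\"ahler surface \((U,\omega)\) with Ricci form
\(-\omega\).

\smallskip
\noindent\emph{Step 3: The function \(G\) vanishes in the limit.}
The exponential map is a local isometry for the pulled-back metric, and it
maps each ball about the origin onto the ball of the same radius about
\(x_n\). By Step~2, there is \(r_1\in(0,r_0)\) such that \(|\nabla G_n|\)
is uniformly bounded on \(B_{2r_1}(x_n)\).

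Suppose that \(G_n(y_n)\geq\gamma>0\) along a subsequence, with
\(y_n\in B_{r_1}(x_n)\). Then \(G_n\geq\gamma/2\) on \(B_{r_2}(y_n)\) for
some \(r_2\in(0,r_1)\) independent of \(n\). By \eqref{eq:bishop},
\[
  \vol B_{r_2}(y_n)\geq A^{-1}r_2^4\vol B_2(y_n)
  \geq A^{-1}r_2^4\vol B_1(x_n).
\]
This contradicts \eqref{eq:good-point}. Hence \(G_n\to0\) uniformly on
\(B_{r_1}(x_n)\). The limit in Step~2 then has \(W=0\) and \(u=2/3\) near
the origin, contrary to Lemma~\ref{lem:local}.
\end{proof}

\section{Quadratic differentials and an explicit constant}
\label{sec:explicit}

Let \(S\) be a closed Riemann surface of genus \(g\geq2\), with its metric
\(\rho^2|dz|^2\) of curvature \(-1\). In this section \(\av{\,\cdot\,}\)
denotes the average over \(S\). A holomorphic quadratic differential
\(q=q_0\,dz^2\) has pointwise norm \(v:=|q_0|/\rho^2\).

\begin{proposition}
\label{prop:quadratic}
Every holomorphic quadratic differential on \(S\) satisfies
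\begin{equation}
\label{eq:quadratic}
  \av v^2\leq\frac{17}{18}\av{v^2}.
\end{equation}
\end{proposition}

The system \(|2K_S|\) has no base points, so differentials with simple zeros
are dense. By continuity, we may assume that \(q\) has simple zeros. Their
number is
\begin{equation}
\label{eq:zeros}
  4g-4=\frac{\area(S)}{\pi}.
\end{equation}

\subsection{The logarithmic gradient}

We now use real Riemannian notation, with \(\Delta=\Div\nabla\). Away from
the zeros of \(q\), the function \(\varphi:=\log v\) is real analytic and
satisfies \(\Delta\varphi=-2\). Set
\[
  t:=|\nabla\varphi|^2,
  \qquad
  E:=\nabla^2\varphi+I,
  \qquad
  h:=\frac{E(\nabla\varphi,\nabla\varphi)}{t}.
\]
The function \(t\) is analytic and unbounded, so its level sets have measure
zero. In particular, \(h\) is defined almost everywhere. The symmetric
tensor \(E\) is trace-free, so
\[
  E^2=\tfrac12|E|^2I,
  \qquad
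  |E|^2\geq2h^2.
\]
Call a function on \([0,\infty)\) \emph{admissible} if it is continuous,
piecewise smooth, and a smooth function of \(1/t\) near \(t=\infty\).

\begin{lemma}
\label{lem:identities}
Let \(k\) and \(\Psi\) be admissible. Suppose that \(\Psi(0)=0\) and that
\(\Psi\) is nondecreasing. Then
\begin{align}
\label{eq:first-order}
  \av{tk'(t)(h-1)-k(t)}&=-k(\infty),\\
\label{eq:second-order}
  \av{2\Psi'(t)(h^2-1)-\Psi(t)}&\leq2\Psi(\infty).
\end{align}
\end{lemma}

\begin{proof}
The vector fields
\[
  V_1:=k(t)\nabla\varphi,
  \qquad
  V_2:=\frac{\Psi(t)}t\,(E+I)\nabla\varphi
\]
are locally Lipschitz away from the zeros of \(q\). Since
\(\nabla t=2(E-I)\nabla\varphi\),
\[
  \Div V_1=2tk'(t)(h-1)-2k(t).
\]
Since \(E+I=\nabla^2\varphi-(\Delta\varphi)I\), Bochner's formula gives
\[
  \Div\bigl((E+I)\nabla\varphi\bigr)
  =|\nabla^2\varphi|^2-(\Delta\varphi)^2-t
  =|E|^2-2-t.
\]
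Moreover, \(\nabla t\cdot(E+I)\nabla\varphi=t(|E|^2-2)\). Therefore
\[
  \Div V_2=\Psi'(t)\bigl(|E|^2-2\bigr)-\Psi(t)
  \geq2\Psi'(t)(h^2-1)-\Psi(t).
\]

Let \(r\) be the distance to a zero of \(q\). As \(r\to0\),
\[
  \nabla\varphi=r^{-1}\partial_r+O(1),
  \qquad
  |E|=O(r^{-2}),
  \qquad
  (E+I)\nabla\varphi=-r^{-3}\partial_r+O(r^{-2}).
\]
Since \(k'\) and \(\Psi'\) are \(O(t^{-2})\), all the integrands above are
bounded. The fluxes of \(V_1\) and \(V_2\) out of a shrinking disk about the
zero tend to \(2\pi k(\infty)\) and \(-2\pi\Psi(\infty)\). The divergence
theorem on the complement of these disks, together with \eqref{eq:zeros},
gives
\[
  \av{\Div V_1}=-2k(\infty),
  \qquad
  \av{\Div V_2}=2\Psi(\infty).\qedhere
\]
\end{proof}

Consider the decreasing bijection
\[
  T:(0,1]\to[0,\infty),
  \qquad
  T(a):=\frac{4(1-a)^2}{a(4+a)},
\]
and define a function \(a\) on \(S\) by \(t=T(a)\). The function \(T\)
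comes from the model \(q=z\,dz^2\) on \(\DD\). There, \(t\) takes the value
\(T(a)\) on the circle about \(0\) that encloses area \(\pi a\). The next
lemma says that on \(S\) the function \(t\) is at least as large, in
distribution, as it is on the model disk of area \(\pi\).

\begin{lemma}
\label{lem:distribution}
For every \(\alpha\in(0,1)\),
\begin{equation}
\label{eq:distribution}
  \area\{a<\alpha\}\geq\alpha\area(S).
\end{equation}
Consequently, \(\av{\psi(a)}\geq\int_0^1\psi\) for every nonincreasing
\(\psi\in C^1([0,1])\).
\end{lemma}

\begin{proof}
Let \(\mathbf 1\) be the indicator function of \(\{a<\alpha\}\). Set
\[
  m:=\frac{4+6a}{a(4+a)},
  \qquad
  \tau:=\frac{1-h}{m}.
\]
Then \(T'/T=-m/(1-a)\) and \(h^2-1=m\tau(m\tau-2)\).

Take \(\Psi:=\max\{\alpha-a,0\}\), viewed as a function of \(t\). On
\(\{a<\alpha\}\) we have \(\Psi'(t)=(1-a)/(mT)\). Using
\(\tau^2\geq2\tau-1\), we find there that
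\[
  2\Psi'(t)(h^2-1)
  =\frac{(2+3a)\tau^2-a(4+a)\tau}{1-a}
  \geq\frac{(4+2a-a^2)\tau-(2+3a)}{1-a}.
\]
Thus \eqref{eq:second-order} gives
\begin{equation}
\label{eq:distribution-one}
  \av{\mathbf 1\left(
    \frac{(4+2a-a^2)\tau}{1-a}-\frac{2+3a}{1-a}-\alpha+a\right)}
  \leq2\alpha.
\end{equation}

To eliminate \(\tau\), put \(c:=5/(1-\alpha)-\alpha\) and take
\[
  k:=\mathbf 1\left(\frac5{1-a}-a-c\right).
\]
This is an admissible function of \(t\), with value \(5-c\) at
\(t=\infty\). On \(\{a<\alpha\}\),
\[
  tk'(t)(h-1)=(1-a)\,\tau\,\frac{dk}{da}
  =\frac{(4+2a-a^2)\tau}{1-a}.
\]
Hence \eqref{eq:first-order} reads
\[
  \av{\mathbf 1\,\frac{(4+2a-a^2)\tau}{1-a}}
  =\av{\mathbf 1\left(\frac5{1-a}-a-c\right)}+c-5.
\]
After substitution into \eqref{eq:distribution-one}, the terms containing
\(a\) cancel, and we are left with
\[
  (3-c-\alpha)\av{\mathbf 1}+c-5\leq2\alpha.
\]
Now \(c+\alpha-3=(2+3\alpha)/(1-\alpha)\) and
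\(c-5-2\alpha=\alpha(2+3\alpha)/(1-\alpha)\). Therefore
\(\av{\mathbf 1}\geq\alpha\), which is \eqref{eq:distribution}.

For the last assertion, average the identity
\(\psi(a)=\psi(1)-\int_a^1\psi'(\alpha)\,d\alpha\) over \(S\) and apply
\eqref{eq:distribution}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:quadratic}]
We construct a function \(D\) that is orthogonal to \(v\) and has a definite
component along the constants.

\smallskip
\noindent\emph{Step 1: The test function.}
Set
\[
  y:=\frac t{4+t},
  \qquad
  x:=1-y,
  \qquad
  V:=\frac{\nabla\varphi}{4+t},
  \qquad
  D:=\Div V+y.
\]
The field \(V\) is bounded, and \(vD=\Div(vV)\). Hence
\begin{equation}
\label{eq:D-means}
  \av{vD}=0,
  \qquad
  \av D=\av y.
\end{equation}
The formula for \(\Div V_1\) in the proof of Lemma~\ref{lem:identities}
gives \(D=p-\xi\), where
\[
  p:=1-x-\frac{x^2}2,
  \qquad
  \xi:=\frac{2th}{(4+t)^2}.
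\]

\smallskip
\noindent\emph{Step 2: The norm of \(D\).}
Note that \(dy/dt=4/(4+t)^2=x^2/4\). With \(\Psi=y^3/3\), inequality
\eqref{eq:second-order} becomes
\[
  \av{\xi^2}\leq\av{\frac13+\frac{y^3}6+\frac{x^2y^2}4}.
\]
Next take \(k=-x+x^2/2+x^3/6\), so that \(dk/dy=p\) and \(k\) vanishes at
\(t=\infty\). Then \eqref{eq:first-order} becomes
\[
  2\av{p\xi}=\av{pxy+k}=\av{-\frac32x^2+\frac23x^3+\frac12x^4}.
\]
Since \(p^2=1-2x+x^3+x^4/4\), these two relations give
\begin{equation}
\label{eq:D-norm}
  \av{D^2}
  \leq\av{\frac32-\frac52x+\frac94x^2-\frac13x^3}
  =\av{\frac{11}{12}-y+\frac54y^2+\frac13y^3}.
\end{equation}

\smallskip
\noindent\emph{Step 3: Comparison with the model.}
Let \(\lambda:=\av v/\av{v^2}\). By \eqref{eq:D-means} and
\eqref{eq:D-norm},
\[
  1-\frac{\av v^2}{\av{v^2}}
  =\av{(1-\lambda v)^2}
  \geq\frac12\av{(1-\lambda v)D}-\frac1{16}\av{D^2}
  \geq\frac{\av{\Lambda(y)}}{192},
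\]
where
\[
  \Lambda(y):=-11+108y-15y^2-4y^3.
\]
The polynomial \(\Lambda\) increases on \([0,1]\), and
\[
  y=\frac{(1-a)^2}{1+2a+2a^2}
\]
is a decreasing function of \(a\). By Lemma~\ref{lem:distribution},
\(\av{\Lambda(y)}\geq\int_0^1\Lambda(y)\,da\).

To evaluate the integral, put \(w:=1+2a\) and
\(\nu:=y-\frac12=(4-3w)/(1+w^2)\). With \(\beta:=\arctan\frac12\),
elementary integration gives
\[
  \int_0^1\nu\,da=2\beta-\frac34\log5,
  \quad
  \int_0^1\nu^2\,da=\frac{25\beta-11}4,
  \quad
  \int_0^1\nu^3\,da=\frac{75\beta-35}4.
\]
Since \(\Lambda=\frac{155}4+90\nu-21\nu^2-4\nu^3\), and since
\(\beta<0.46365\) and \(\log5<1.60944\), we obtain
\[
  \int_0^1\Lambda(y)\,da
  =\frac{526-105\beta-270\log5}4
  >10.69>\frac{192}{18}.
\]
This proves \eqref{eq:quadratic}.
\end{proof}

\subsection{Semistable fibrations}

Let \(f\) be as in Theorem~\ref{thm:explicit}, and let \(C^\circ\subset C\)
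be the set of regular values. The universal cover of \(C^\circ\) has a
nonconstant holomorphic map to Teichm\"uller space, which is a bounded
domain. Hence \(C^\circ\) is hyperbolic. Its complete metric of curvature
\(-1\) has area form \(dA_{C^\circ}\) and total area \(2\pi(2b-2+s)\).

Let \(\zeta\) be a local coordinate on \(C^\circ\), and let \(d^2\zeta\) be
Lebesgue measure. On the fiber \(S=f^{-1}(\zeta)\), the Kodaira--Spencer
class of \(\partial/\partial\zeta\) is represented by a harmonic Beltrami
differential \(\mu=\overline{q_0}/\rho^2\), where \(q=q_0\,dz^2\) is
holomorphic. Its Weil--Petersson and Teichm\"uller norms are
\[
  \lVert\mu\rVert_{\mathrm{WP}}^2:=\int_S|\mu|^2\,dA,
  \qquad
  \lVert\mu\rVert_{\mathrm T}
  :=\sup_{q'\neq0}
  \frac{\left|\int_S\mu\,q_0'\,d^2z\right|}{\int_S|q_0'|\,d^2z},
\]
where \(q'=q_0'\,dz^2\) runs over the holomorphic quadratic differentials.

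We use two classical theorems. Wolpert computed the curvature of the
fiberwise hyperbolic metric on \(K_f\), and proved that it gives the correct
intersection numbers in the presence of nodal fibers
(see \cite{Wol86,Wol90}). In our normalization, his result is
\begin{equation}
\label{eq:wolpert}
  K_f^2=\frac1{\pi^2}\int_{C^\circ}
  \lVert\mu\rVert_{\mathrm{WP}}^2\,d^2\zeta.
\end{equation}
The constant arises as follows. The Chern form of \(K_f\) has vertical part
\(dA/2\pi\) and horizontal part \(H\,d^2\zeta/\pi\), where
\((1-\frac12\Delta)H=|\mu|^2\). Hence
\(\int_SH\,dA=\lVert\mu\rVert_{\mathrm{WP}}^2\).

Royden proved that the Teichm\"uller metric is the Kobayashi metric of
Teichm\"uller space (see \cite{Roy71}). Thus a holomorphic family over
\(\DD\) satisfies \(\lVert\mu\rVert_{\mathrm T}\leq(1-|\zeta|^2)^{-1}\).
On \(C^\circ\) this says that
\begin{equation}
\label{eq:royden}
  \lVert\mu\rVert_{\mathrm T}^2\,d^2\zeta\leq\frac14\,dA_{C^\circ}.
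\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:explicit}]
Suppose that \(\mu\neq0\), and take \(q'=q\) in the definition of
\(\lVert\mu\rVert_{\mathrm T}\). Since \(|\mu|=v\),
Proposition~\ref{prop:quadratic} gives
\[
  \lVert\mu\rVert_{\mathrm{WP}}^4
  \leq\lVert\mu\rVert_{\mathrm T}^2\Bigl(\int_Sv\,dA\Bigr)^2
  \leq\frac{17}{18}\area(S)\,
  \lVert\mu\rVert_{\mathrm T}^2\,\lVert\mu\rVert_{\mathrm{WP}}^2.
\]
Hence, at every point of \(C^\circ\),
\[
  \lVert\mu\rVert_{\mathrm{WP}}^2
  \leq\frac{17}{18}\cdot2\pi(2g-2)\,\lVert\mu\rVert_{\mathrm T}^2.
\]
Combining this with \eqref{eq:wolpert} and \eqref{eq:royden}, we obtain
\[
  K_f^2\leq\frac1{\pi^2}\cdot\frac{17}{18}\cdot2\pi(2g-2)
  \cdot\frac{2\pi(2b-2+s)}4,
\]
which is \eqref{eq:canonical-class}.

For a Kodaira fibration, \(s=0\) and \(c_2(X)=(2g-2)(2b-2)\). Moreover,
\[
  K_f^2=c_1^2(X)-2c_2(X)=3\operatorname{sign}(X).
\]
This gives \eqref{eq:slope}.
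\end{proof}

The same factor appears in Arakelov's inequality.

\begin{corollary}
\label{cor:arakelov}
Under the hypotheses of Theorem~\ref{thm:explicit},
\[
  \deg f_*\mathcal O_X(K_f)\leq\frac{17}{18}\cdot\frac g2\,(2b-2+s).
\]
\end{corollary}

\begin{proof}
Combine \eqref{eq:canonical-class} with the slope inequality
\(gK_f^2\geq(4g-4)\deg f_*\mathcal O_X(K_f)\) (see \cite{Xia87}).
\end{proof}

\section{Questions on optimal slopes}
\label{sec:questions}

Let \(r_{\mathrm{Kod}}\) be the supremum of the slopes of Kodaira
fibrations. Let \(c_{\mathrm{can}}\) be the least constant that can replace
\(17/18\) in \eqref{eq:canonical-class}. Then
\begin{equation}
\label{eq:intervals}
  \frac83\leq r_{\mathrm{Kod}}\leq2+c_{\mathrm{can}},
  \qquad
  \frac56\leq c_{\mathrm{can}}\leq\frac{17}{18}.
\end{equation}
The first lower bound is that of \cite{CR09}. For the second, consider the
classical family of genus-two curves \(w^3=z(z-1)(z-\zeta)^2\). It acquires
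a semistable model after a base change of some degree \(d\), branched only
over \(0,1,\infty\). Then \(2b-2+s=d\).

The stable model is a triple cover of the pullback of the universal curve
\(\overline{\mathcal M}_{0,5}\to\overline{\mathcal M}_{0,4}\). Its relative
canonical class is the pullback of \(K'+\frac23\sum\sigma_i\), where \(K'\)
is the relative canonical class of the universal curve and
\(\sigma_1,\dots,\sigma_4\) are its disjoint sections. From \(K'^2=-3\),
\(K'\cdot\sigma_i=1\) and \(\sigma_i^2=-1\) we get
\[
  K_f^2=3d\Bigl(-3+\frac{16}3-\frac{16}9\Bigr)
  =\frac56\,(2g-2)(2b-2+s).
\]

\begin{problem}
Find \(r_{\mathrm{Kod}}\) and \(c_{\mathrm{can}}\). Is
\(c_{\mathrm{can}}=5/6\)?
\end{problem}

Theorem~\ref{thm:explicit} charges \(2g-2\) for every singular fiber, even
for one with a single node. It therefore gives no value for the constant in
Theorem~\ref{thm:main}.

\begin{problem}
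Find an explicit admissible value of \(\eps_0\). What is the infimum of
\(e_f/c_2(X)\) over all fibrations on smooth compact ball quotients?
\end{problem}

\end{document}
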